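\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmks*}{Remarks}
\newtheorem*{conj*}{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The intersection spectrum conjecture for one-frequency operators of arbitrary range and width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Last conjectured that the absolutely continuous spectrum of a quasi-periodic Schr\"odinger operator is the limit of the intersection spectra of its periodic approximants. We consider this question for all analytic one-frequency operators, with matrix coefficients and hopping of infinite range, at every irrational frequency.

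We prove the conjecture outside the set of energies at which all the Aubry duals of the operator have absolutely continuous spectrum. Outside this set, the spectrum and the absolutely continuous spectrum are also stable under arbitrary small changes of the frequency and of the coefficients. A version with fixed phase holds with no exceptional set.

An explicit operator on a strip of width two shows that the exceptional set cannot be omitted. The proofs of the main theorems use neither transfer matrices nor reducibility.
\end{abstract}

\section{Introduction}

Our subject is the family of self-adjoint operators on $\ell^2(\Z;\mathbb{C}^N)$ with matrix elements
\begin{equation}\label{eq:H}
H_{\alpha,\theta}(n,n')=b_{n'-n}\big(\theta+\pi\alpha(n+n')\big),\qquad \alpha,\theta\in\R .
\end{equation}
The coefficients come from a \emph{symbol}
\[ h(k,\theta)=\sum_{l\in\Z}b_l(\theta)e^{ilk}=\sum_{m\in\Z^2}a_me^{i(m_1k+m_2\theta)}, \]
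which takes values in the Hermitian $N\times N$ matrices and is analytic: for some $\eta>0$,
\[ \|h\|=\sum_m\|a_m\|e^{\eta|m|}<\infty . \]
Convergence of symbols refers to this norm. The Schr\"odinger operator with potential $f$ has $N=1$ and $h=2\cos k+f(\theta)$. The class also contains Schr\"odinger operators on strips, block Jacobi matrices (singular or not), and long-range operators.

Let $\sigma(\alpha,\theta)$ be the spectrum of $H_{\alpha,\theta}$. For $\alpha\notin\Q$, let $\cA(\alpha)$ be an essential support of the absolutely continuous spectrum. By ergodicity, it is the same for almost every $\theta$. Set
\[ S_+(\alpha)=\bigcup_\theta\sigma(\alpha,\theta),\qquad
S_-(\alpha)=\begin{cases}\bigcap_\theta\sigma(\alpha,\theta),&\alpha\in\Q,\\ \cA(\alpha),&\alpha\notin\Q .\end{cases} \]
We write $S_\pm(\alpha;h)$ when the symbol needs to be displayed. Shamis \cite{Sh} stated the following conjecture of Last for Schr\"odinger operators, and proved one inclusion together with a weak form of the other.

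\begin{conj*}
If $\alpha\notin\Q$, then $S_-(p/q)\to\cA(\alpha)$ as $p/q\to\alpha$.
\end{conj*}

The scalar Schr\"odinger case is now well understood. Jitomirskaya and Marx \cite{JM} proved that the indicator functions converge almost everywhere along continued fraction convergents; see \cite{Z,CGYZ} for less regular potentials. Following work of Gorodetski and Kleptsyn \cite{GK} on the almost Mathieu operator, Jitomirskaya, Li and Shao \cite{JLS} proved convergence in measure along every sequence of frequencies. They also showed that almost everywhere convergence can fail along a general sequence. The proofs in \cite{JM,JLS} depend on the conjugacy of $SL_2(\R)$ cocycles to rotations \cite{AFK}.

For (\ref{eq:H}) this tool is missing. On a strip, vanishing and positive Lyapunov exponents occur at the same energy. For infinite range there is no finite transfer matrix (see \cite{LWYZ} for a dynamical approach to such operators). It turns out that the answer changes as well.

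For $M\in SL_2(\Z)$, call $h^M(x)=h(Mx)$, $x=(k,\theta)$, a \emph{dual} of $h$. The rotation by $\pi/2$ gives the usual Aubry dual. Define the \emph{crossing set}
\[ \cC(\alpha)=\bigcap_{M\in SL_2(\Z)}\cA(\alpha;h^M)\ \subset\ \cA(\alpha). \]
Thus an energy lies outside $\cC$ as soon as one dual has no absolutely continuous spectrum there. Below, $p_j/q_j$ are the convergents of $\alpha$, and $|\cdot|$ is Lebesgue measure.

\begin{thm}\label{thm:main}
Let $h$ be an analytic symbol and let $\alpha\notin\Q$.
\begin{enumerate}
\item[(a)] $\one_{S_\pm(p_j/q_j)}(E)\to\one_{S_\pm(\alpha)}(E)$ for almost every $E\notin\cC(\alpha)$.
\item[(b)] For any real $\alpha_n\to\alpha$ and any $h_n\to h$,
\[ \Big|\big(S_\pm(\alpha_n;h_n)\,\triangle\,S_\pm(\alpha;h)\big)\setminus\cC(\alpha)\Big|\longrightarrow0 . \]
\end{enumerate}
\end{thm}

If the phase is kept fixed, no energies have to be excluded.

\begin{thm}\label{thm:fixed}
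For every analytic symbol and every $\alpha\notin\Q$,
\[ \sup_\theta\big|\sigma(p_j/q_j,\theta)\,\triangle\,\cA(\alpha)\big|\to0,\qquad
\big|S_+(p_j/q_j)\,\triangle\,S_+(\alpha)\big|\to0 . \]
\end{thm}

The next theorem shows that $\cC$ cannot be dropped from Theorem~\ref{thm:main}, and that Theorem~\ref{thm:fixed} does not extend to arbitrary approximants.

\begin{thm}\label{thm:ex}
For every $\alpha\notin\Q$ there is a block Jacobi symbol, with $N=2$ and trigonometric polynomial coefficients, such that $\cA(\alpha)=[-2,2]$ and the following holds whenever $0<|\beta-\alpha|<1/4$.
\begin{enumerate}
\item[(a)] If $\beta\in\Q\setminus\Z$, the set $S_-(\beta)\cap[-2,2]$ is finite.
\item[(b)] If $\beta\notin\Q$, then $|\cA(\beta)\cap[-2,2]|=0$.
\end{enumerate}
In particular, the conjecture fails for this symbol along every sequence $p/q\to\alpha$.
\end{thm}

\begin{rmks*}\hfill
\begin{enumerate}
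\item If $h=h(k)$, the Aubry dual is a multiplication operator, so $\cC$ is empty. Hence $|\cA(\alpha;h+\lambda g)\triangle\cA(\alpha;h)|\to0$ as $\lambda\to0$, for every analytic $g$. This is a theorem of Dinaburg--Sinai type \cite{DS} for any range, any width and every irrational frequency. For the scalar Schr\"odinger case, see \cite{AFK}.
\item For scalar Schr\"odinger operators $|\cC|=0$; we check this at the end of Section~\ref{s:pfs}. Theorem~\ref{thm:main} therefore extends the results of \cite{JM,JLS} at irrational $\alpha$.
\item We expect $|\cC|=0$ for typical symbols, but do not prove it. Rational limits $\alpha$, which \cite{JLS} also covers, are not treated here.
\end{enumerate}
\end{rmks*}

Here is the heuristic picture. For rational frequency, draw the curves in the $(k,\theta)$-plane on which $E$ is a Bloch eigenvalue. Then $E\in S_-$ means that they meet every line $\theta=\mathrm{const}$. If one dual is an insulator at energy $E$, the curves are close to parallel straight lines, and this configuration is stable. If lines of two directions cross, an arbitrarily weak coupling can reconnect them and leave some values of $\theta$ uncovered.

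In Section~\ref{s:prel} we show that the absence of absolutely continuous spectrum gives an upper bound on cofactors, and that this bound survives perturbations. Section~\ref{s:chamb} contains the statements that take the place of Chambers' formula. They compare the spectra at consecutive convergents of any nearby frequency, with summable losses. Theorems~\ref{thm:main} and~\ref{thm:fixed} are proved in Section~\ref{s:pfs}, and Theorem~\ref{thm:ex} in Section~\ref{s:ex}.

Several ideas are borrowed. Complexification of the phase is the basis of Avila's global theory \cite{Av}. Cofactor bounds for long-range operators appear in the work of Bourgain and Jitomirskaya \cite{BJ}. Jitomirskaya and Krasovsky \cite{JK} used short approximate eigenvectors to improve the continuity of the spectrum at positive Lyapunov exponent. The index argument in Proposition~\ref{prop:step} is a form of Thouless' pump \cite{T}.

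\section{Preliminaries}\label{s:prel}

Unless stated otherwise, $C,c>0$ depend only on $N$, $\eta$ and an upper bound for $\|h\|$. We write $X$ for multiplication by $n$, and $H_\Lambda$ for the restriction of $H$ to an interval $\Lambda\subset\Z$. Since $\|H(n,n')\|\le Ce^{-\eta|n-n'|}$, cutting $H$ at a bond is a perturbation of trace norm at most $C$.

\subsection{Periodic operators and duals}\label{s:per}

We have $H_{\alpha,\theta}=\sum a_m\otimes W_m$, where
\[ (W_m\psi)(n)=e^{im_2(\theta+\pi\alpha(2n+m_1))}\psi(n+m_1). \]
These unitaries satisfy $W_mW_{m'}=e^{i\pi\alpha(m_1m_2'-m_2m_1')}W_{m+m'}$. Translation by $n$ sites replaces $\theta$ with $\theta+2\pi n\alpha$.

Let $\alpha=p/q$ in lowest terms. Let $W_m^0$ be the action of $W_m$, with $\theta=0$, on $q$-periodic sequences. The Bloch fibres are
\[ H[x]=\sum_m e^{im\cdot x}a_m\otimes W^0_m,\qquad x=(k,\theta). \]
Their eigenvalues $E_1(x)\le\dots\le E_{Nq}(x)$ are $C$-Lipschitz and $2\pi/q$-periodic in both variables, and $\sigma(p/q,\theta)=\bigcup_iE_i(\R\times\{\theta\})$. Both $\sigma(p/q,\theta)$ and $S_+(p/q)$ are unions of at most $Nq$ intervals. If $S$ is either of them, then
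\begin{equation}\label{eq:nbhd}
|\{E\notin S:\ \dist(E,S)\le\delta\}|\le2Nq\delta .
\end{equation}

Every irreducible representation of the above relations is equivalent to $e^{im\cdot x_0}W^0_m$ for some $x_0$. This applies to $m\mapsto W^0_{M^Tm}$. Consequently,
\begin{equation}\label{eq:dual}
\text{the fibre of $h^M$ at $x$ is unitarily equivalent to $H[Mx+x_0]$,}
\end{equation}
with $x_0$ independent of $x$.

Now let $\alpha$ be arbitrary. If $u$ is supported in $[-L,L]$, $L\ge1$, then
\begin{equation}\label{eq:move}
\|(H_{\alpha,\theta}-H_{\beta,\theta})u\|\le CL|\alpha-\beta|\,\|u\| .
\end{equation}
Let $\varphi(n)=(1-|n|/L)_+$, let $\varphi_s$ be its translates, and put $Z=\sum\varphi(n)^2$. Then $\sum_s\|\varphi_s\psi\|^2=Z\|\psi\|^2$ and $\sum_s\|[H,\varphi_s]\psi\|^2\le CZL^{-2}\|\psi\|^2$. Hence for every $E\in\sigma(\alpha,\theta)$ there is $u\ne0$, supported on at most $2L$ consecutive sites, with
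\begin{equation}\label{eq:tent}
\|(H-E)u\|\le CL^{-1}\|u\|,\qquad \|(H-E)u\|_\infty\le CL^{-1/2}\|u\|_\infty .
\end{equation}
As in \cite{AMS}, (\ref{eq:move}) and (\ref{eq:tent}) show that $S_+(\alpha;h)$ is continuous in $(\alpha,h)$ in the Hausdorff metric. By (\ref{eq:dual}), all duals therefore have the same $S_+(\alpha)$, for every $\alpha$.

Finally, let $e_1=(1,0)$. Then
\begin{equation}\label{eq:triv}
\cA(\alpha;h^M)=\cA(\alpha;h)\quad\text{if } Me_1=\pm e_1 .
\end{equation}
Indeed, such $M$ are implemented by the reflection $n\mapsto-n$ and by the multiplications by $e^{ir(\theta n+\pi\alpha n^2)}$, $r\in\Z$.

\subsection{The asymptotic velocity}

Fix $\alpha\notin\Q$ and write $\cA=\cA(\alpha)$. Let $\cM$ be the von Neumann algebra of bounded measurable families $B_\theta$ that transform under translations as $H_{\alpha,\theta}$ does. It carries the faithful finite trace
\[ \tau(B)=\frac1{2\pi}\int_0^{2\pi}\tr B_\theta(0,0)\,d\theta,\qquad\|B\|_2^2=\tau(B^*B). \]
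Let $\partial_1H=i[H,X]$ and $\partial_2H$ be the operators with symbols $\partial_kh$ and $\partial_\theta h$. For $a=1,2$, put $\partial_aH(t)=e^{itH}\partial_aHe^{-itH}$ and
\[ v_{a,T}=\frac1T\int_0^T\partial_aH(t)\,dt,\qquad s_{a,T}=-\int_0^T\Big(1-\frac tT\Big)\partial_aH(t)\,dt . \]
These operators have analytic symbols, since our norm is submultiplicative for the operator product. Integration by parts gives
\begin{equation}\label{eq:cob}
\partial_aH=v_{a,T}+i[H,s_{a,T}] .
\end{equation}
By the mean ergodic theorem, $v_{a,T}\to v_a$ in $\|\cdot\|_2$ as $T\to\infty$. The limit $v_a\in\cM$ is self-adjoint and commutes with $H$. Moreover, $\tau(B\,\partial_aH)=\tau(Bv_a)$ whenever $B$ commutes with $H$.

Asymptotic velocities of this kind were studied in \cite{AK,GeK}. The two halves of part (b) below adapt arguments of Voiculescu \cite{V} and Guarneri \cite{Gu}.

\begin{lemma}\label{lem:vel}
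(a) $v_1$ and $v_2$ commute.

(b) For a Borel set $Y\subset\R$, we have $v_1\one_Y(H)=0$ if and only if $|Y\cap\cA|=0$.
\end{lemma}

\begin{proof}
(a) Let $\cM$ act on $L^2(\cM,\tau)$ from the left, and let $D_a$ multiply the coefficient of $W_m$ by $m_a$. Then
\[ T^{-1}e^{iTH}D_ae^{-iTH}=T^{-1}D_a-v_{a,T}\longrightarrow-v_a \]
on finite sums, hence in the strong resolvent sense. For each $T$ the resolvents for $a=1$ and $a=2$ commute. So do their limits.

(b) Let $J_\theta=i[H_{\alpha,\theta},\one_{n>0}]$, a trace class operator. Covariance gives
\[ \tau(B\,\partial_1H)=\frac1{2\pi}\int_0^{2\pi}\tr(B_\theta J_\theta)\,d\theta . \]
Suppose $|Y\cap\cA|=0$ and take $B=v_1\one_Y(H)$, so that the left side is $\|B\|_2^2$. For almost every $\theta$, the projection $\one_Y(H_{\alpha,\theta})$ is carried by a Lebesgue null set. Cover this set by disjoint intervals $I$ of total length at most $\epsilon$, and let $P_I$ be their spectral projections. Then $\|P_IJP_I\|\le|I|$. If $J=J'+J''$ with $J'$ of rank $r$, the inequalities for singular values give
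\[ \|P_IJP_I\|_{\rm tr}\le r|I|+\|P_IJ''P_I\|_{\rm tr}. \]
Thus $|\tr(BJ)|=|\sum_I\tr(BP_IJP_I)|\le\|B\|(r\epsilon+\|J''\|_{\rm tr})$. Letting $\epsilon\to0$ and then $\|J''\|_{\rm tr}\to0$, we get $B=0$.

Conversely, suppose $v_1\one_Y(H)=0$ and $|Y\cap\cA|>0$. On a set of $\theta$ of positive measure, choose measurably unit vectors $\psi_\theta$ in the range of $\one_Y(H)$ whose spectral measures have densities bounded by one constant $R$. By Plancherel's theorem,
\begin{equation}\label{eq:dwell}
\int_\R|(e^{-itH}\psi)(n)|^2dt\le2\pi RN\quad\text{for all }n .
\end{equation}
For finitely supported $\phi$ we have $\|Xe^{-itH}\phi\|\le\|X\phi\|+t\|v_{1,t}\phi\|$. Here $\|v_{1,t}\phi\|$ tends, in measure in $\theta$, to $\|v_1\phi\|\le C\|\phi-\psi\|$. It follows that $\|\one_{|n|>\epsilon t}e^{-itH}\psi\|\to0$ in measure, for each $\epsilon>0$. Averaging over $\theta$ and $t\in[0,T]$ and using (\ref{eq:dwell}), we obtain $1\le4\pi RN\epsilon$. This is false for small $\epsilon$.
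\end{proof}

\subsection{A substitute for the Lyapunov exponent}

Let $\nu(Y)=\tau(\one_Y(H))$ be the density of states, and let $\Gamma(z)=\int\ln|t-z|\,d\nu(t)$. The same formulas define $\nu$ and $\Gamma$ for rational frequencies. The moments of $\nu$ are continuous in $(\alpha,h)$. Hence $\Gamma$ depends continuously on $(\alpha,h)$ as an element of $L^1_{\rm loc}(\R)$.

For $0<y<\eta/2$, set
\[ H^y=e^{yX}He^{-yX}\in\cM,\qquad\Gamma(E,y)=\tau\ln|H^y-E| . \]
We use the theorem of Fuglede and Kadison \cite{FK}: $\tau\ln|BB'|=\tau\ln|B|+\tau\ln|B'|$ for $B,B'\in\cM$.

\begin{lemma}\label{lem:flat}
For almost every $E\notin\cA$,
\[ \limsup_{y\to+0}\ \frac{\Gamma(E,y)-\Gamma(E)}y\le0 . \]
\end{lemma}

\begin{proof}
Fix $T$ and $\delta>0$, and write $v=v_{1,T}$, $s=s_{1,T}$. Since $H^y=H+iy\,\partial_1H+O(y^2)$, formula (\ref{eq:cob}) gives
\[ e^{-ys}H^ye^{ys}=H+B,\qquad B=iyv+O(y^2). \]
Let $G=(H-E-i\delta y)^{-1}$. Apply the inequality $\tau\ln|F|\le\frac12\tau(FF^*-1)$ to $F=G(H-E+B)$. As $|G|^2(H-E)^2\le1$, this yields
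\[ \Gamma(E,y)\le\Gamma(E+i\delta y)+\tfrac12\tau\big(|G|^2(H-E)(B+B^*)\big)+\tfrac12\tau\big(|G|^2BB^*\big). \]
Let $\mu_T(Y)=\tau(v^2\one_Y(H))$, and let $E$ be a point at which $\nu$ and $\mu_T$ have finite derivatives. By Fatou's theorem on Poisson integrals, as $y\to+0$,
\[ \delta y\,\tau(|G|^2)\to\pi\nu'(E),\qquad\delta y\,\tau(|G|^2v^2)\to\pi\mu_T'(E), \]
and $\Gamma(E+i\delta y)=\Gamma(E)+\pi\delta y\,\nu'(E)+o(y)$. Since $B+B^*=O(y^2)$, the middle term is $O(y^2\tau(|G|^2)^{1/2})=o(y)$. Also $BB^*=y^2v^2+O(y^3)$. So the upper limit in the lemma is at most
\[ \pi\delta\,\nu'(E)+\frac{\pi}{2\delta}\,\mu_T'(E). \]
By Lemma~\ref{lem:vel}, $\mu_T(\R\setminus\cA)\to0$ as $T\to\infty$. Hence $\mu_T'\to0$ almost everywhere off $\cA$ along a subsequence. It remains to let $\delta\to0$.
\end{proof}

Put $I_0=[-\|h\|-1,\|h\|+1]$. We write $H'$ for operators with symbol $h'$, and $\adj$ for the adjugate matrix.

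\begin{lemma}\label{lem:adj}
Let $\epsilon>0$. There exist $y\in(0,\eta/2)$, $\ell_0$, a neighbourhood of $(\alpha,h)$, and a set $K_0\subset I_0\setminus\cA$ with $|I_0\setminus(\cA\cup K_0)|<\epsilon$, such that
\[ \big\|\adj\big((H'_{\beta,\theta})_\Lambda-E\big)(n,n')\big\|\le\exp\Big[\ell\Big(\Gamma(E)+\frac y{30}\Big)-y|n-n'|\Big] \]
for all $(\beta,h')$ in the neighbourhood, all $\theta$, all $E\in K_0$, and all intervals $\Lambda$ of $\ell\ge\ell_0$ sites.
\end{lemma}

\begin{proof}
Let $F(t)=\frac12\ln(t+\rho^2)$. By Lemma~\ref{lem:flat} and monotone convergence, we can choose $y$, then $\rho>0$ and $K_0$, so that
\[ \tau F(|H^y-E|^2)\le\Gamma(E)+y/40\qquad(E\in K_0). \]
Let $B=e^{yX}(H'_{\beta,\theta}-E)e^{-yX}$. The norm of $\adj B_\Lambda$ is the product of all singular values of $B_\Lambda$ but the smallest. Hence
\[ \ln\|\adj B_\Lambda\|\le\tr F(B_\Lambda^*B_\Lambda)-\ln\rho . \]
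Approximate $F$ uniformly by a polynomial $P$. The trace norm of $[B,\one_\Lambda]$ is bounded, so
\[ \tr P(B_\Lambda^*B_\Lambda)=\sum_{n\in\Lambda}g(\theta+2\pi n\beta)+O(1),\qquad g(\theta)=\tr P(B^*B)(0,0). \]
The function $g$ is jointly continuous in $\theta,\beta,h',E$. At $(\beta,h')=(\alpha,h)$, unique ergodicity gives $\ell_1$ such that the averages over $\ell_1$ consecutive sites are as close as we wish to $\tau P(|H^y-E|^2)$, uniformly in $\theta$ and $E\in I_0$. This persists in a neighbourhood of $(\alpha,h)$. There it extends to all $\ell\gg\ell_1$, by splitting $\Lambda$ into blocks.

Thus $\|\adj B_\Lambda\|\le\exp[\ell(\Gamma(E)+y/30)]$. The $(n,n')$ block of $\adj B_\Lambda$ is $e^{y(n-n')}$ times that of the Hermitian matrix $\adj(H'_\Lambda-E)$, and the lemma follows.
\end{proof}

\section{Substitutes for Chambers' formula}\label{s:chamb}

As in \cite{Sh}, the starting point is the $2\pi/q$-periodicity in $\theta$.

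\begin{lemma}\label{lem:trace}
Let $|\beta-p/q|\le q^{-2}$, let $\Lambda$ be an interval whose length $\ell$ is a multiple of $q$, and let $F$ be Lipschitz. Then both $\ell^{-1}\tr F((H_{\beta,\theta})_\Lambda)$ and $\int F\,d\nu_\beta$ differ from $q^{-1}\tr F(H_{p/q}[0])$ by at most $C\,\mathrm{Lip}(F)/q$.
\end{lemma}

\begin{proof}
For Hermitian matrices, $|\tr F(B)-\tr F(B')|\le\mathrm{Lip}(F)\|B-B'\|_{\rm tr}$. Cut $\Lambda$ into blocks of length $q$. In each block, replace $\beta$ by $p/q$ and impose periodic boundary conditions. This produces a fibre $H_{p/q}[0,\theta']$, and by periodicity we may assume $|\theta'|\le2\pi/q$. Finally replace $\theta'$ by $0$. Each step costs at most $C$ per block in trace norm. For the second quantity, average over $\theta$ and let $\ell\to\infty$.
\end{proof}

In the rest of this section, $p_j/q_j$ denote the convergents of a frequency $\alpha'$ close to $\alpha$. If $\alpha'$ is rational, they form a finite sequence ending with $\alpha'$. Recall that $q_{j+2}\ge2q_j$. The set $\cA$ always refers to the unperturbed pair $(\alpha,h)$.

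\begin{prop}\label{prop:short}
Let $\epsilon>0$. There exist $j_0$ and a neighbourhood of $(\alpha,h)$ such that every $(\alpha',h')$ in it admits a set $K$, with $|\R\setminus(\cA\cup K)|<3\epsilon$, having the following property.

Let $j\ge j_0$, $p/q=p_j/q_j$ and $\beta\in\{\alpha',p/q\}$. If $E\in K$ lies in the spectrum of $H'_{\beta,\theta}$, then there is a unit vector $u$, supported on at most $3qj^{-2}$ consecutive sites, with
\[ \|(H'_{\beta,\theta}-E)u\|_{\ell^1}\le q^{-30}. \]
\end{prop}

\begin{proof}
Take $y$ and $K_0$ from Lemma~\ref{lem:adj}. Constants in this proof may depend on $y$. For a small neighbourhood and large $j_0$, that lemma applies to $(\beta,h')$, and the spectrum lies in $I_0$. Let $\Gamma'$ be the function $\Gamma$ of the pair $(\alpha',h')$. Shrinking the neighbourhood, we have
\begin{equation}\label{eq:GG}
\Gamma(E)\le\Gamma'(E)+y/60
\end{equation}
on $I_0$, outside a set of measure less than $\epsilon$.

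Let $\rho=j^{-4}$ and $q_*=q_{\lfloor j/2\rfloor}$. Both $q_*$ and $q/q_*$ grow at least exponentially in $j$. For large $j$ we can therefore choose a multiple $\ell$ of $q_*$ with $\rho q\le\ell\le2\rho q$, and then $\ell\ge\sqrt q$.

\emph{Good intervals.} Let $\lambda_i$ be the eigenvalues of the restriction of $H'_{p/q,0}$ to $[n,n+\ell)$. Call $n$ \emph{bad} for $E$ if
\[ \min_i|\lambda_i-E|\le\frac{2C_1}q\qquad\text{or}\qquad\sum_i\ln\Big(1+\frac{\rho^2}{(\lambda_i-E)^2}\Big)>\frac{y\ell}{100}. \]
The constant $C_1$ is specified below. Since $\int\ln(1+\rho^2/t^2)\,dt=2\pi\rho$, each $n$ is bad for a set of energies of measure at most $Cj^{-4}$. So, outside a set of measure $Cj^{-2}$, at most $qj^{-2}$ residues modulo $q$ are bad.

Remove from $K_0$ these exceptional sets for all $j\ge j_0$, as well as the set where (\ref{eq:GG}) fails. Add $\R\setminus I_0$, and call the result $K$. The bound on the measure holds if $j_0$ is large.

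Let $E\in K$ be in the spectrum. By (\ref{eq:tent}), after a translation, there is $\psi$ with $|\psi(0)|=\|\psi\|_\infty=1$ and with $\|(H'_{\beta,\theta}-E)\psi\|_\infty$ as small as we please. Choose $n_1$ so that $\theta$ is within $2\pi/q$ of $2\pi n_1p/q$, modulo $2\pi$. For $\Lambda=[n,n+\ell)\subset[-q,q]$, the matrix $B=(H'_{\beta,\theta})_\Lambda$ is within $C_1/q$ of the restriction of $H'_{p/q,0}$ to $\Lambda+n_1$. This fixes $C_1$. Call $\Lambda$ \emph{good} if $n+n_1$ is not bad.

\emph{Decay in a good interval.} If $\Lambda$ is good, the eigenvalues $\lambda_i'$ of $B$ satisfy $|\lambda'_i-E|\ge|\lambda_i-E|/2$. Apply Lemma~\ref{lem:trace}, with denominator $q_*$ and $F(t)=\ln|t-E-i\rho|$, to the frequencies $\beta$ and $\alpha'$. We get
\[ \begin{split}
\ln|\det(B-E)|&=\tr F(B)-\frac12\sum_i\ln\Big(1+\frac{\rho^2}{(\lambda'_i-E)^2}\Big)\\
&\ge\ell\Big(\Gamma'(E+i\rho)-\frac C{\rho q_*}-\frac y{50}\Big)\ge\ell\Big(\Gamma'(E)-\frac y{20}\Big).
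\end{split} \]
Together with Lemma~\ref{lem:adj} and (\ref{eq:GG}), this gives
\[ \|(B-E)^{-1}(n',n'')\|\le e^{y\ell/10-y|n'-n''|}. \]
Up to an arbitrarily small error, the value of $(B-E)\one_\Lambda\psi$ at $n''\in\Lambda$ is at most $Ce^{-\eta\dist(n'',\Z\setminus\Lambda)}$. Hence $|\psi|\le e^{-c\ell}$ on the middle third of $\Lambda$.

\emph{Truncation.} On each side of $0$ there is a good interval within distance $qj^{-2}+1$. Let $u$ be the restriction of $\psi$ to the sites between the centres of these two intervals. Then $\|u\|\ge1$, and
\[ \|(H'_{\beta,\theta}-E)u\|_{\ell^1}\le Ce^{-c\ell}\le q^{-30}. \]
Normalizing $u$ completes the proof.
\end{proof}

In the next two propositions we keep this setting, enlarging $j_0$ if necessary. All spectra refer to the symbol $h'$, and $p/q=p_j/q_j$ with $j\ge j_0$.

\begin{prop}\label{prop:thin}
For every $\theta$,
\begin{equation}\label{eq:thin}
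|K\cap\sigma(p/q,\theta)|\le2Nq^{-29}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:down}
|K\cap S_+(\alpha')\setminus S_+(p/q)|\le Cj^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Take $\beta=p/q$ and sum the translates of $u$ by multiples of $q$. Their supports are disjoint, so $E$ is within $q^{-30}$ of one of the $Nq$ eigenvalues of $H'[0,\theta]$. This proves (\ref{eq:thin}).

Next take $\beta=\alpha'$. By (\ref{eq:move}), every $E\in K\cap S_+(\alpha')$ is within $Cj^{-2}/q$ of $S_+(p/q)$. Now use (\ref{eq:nbhd}).
\end{proof}

\begin{prop}\label{prop:step}
If $p'/q'$ is the convergent following $p/q$, then
\[ |K\cap S_+(p/q)\setminus S_+(p'/q')|\le Cj^{-2}. \]
\end{prop}

\begin{proof}
By (\ref{eq:nbhd}), it suffices to show that
\begin{equation}\label{eq:goal}
\dist(E,S_+(p'/q'))\le Cj^{-2}/q'
\end{equation}
for all $E\in K\cap S_+(p/q)$ outside a set of measure $C/q$. Recall that $|p/q-p'/q'|=1/(qq')$. If $q'\le q^{20}$, then (\ref{eq:goal}) follows from Proposition~\ref{prop:short} and (\ref{eq:move}). Assume from now on that $q'>q^{20}$.

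\emph{Two phases with different band counts.} Discard the energies within $q^{-2}$ of an endpoint of one of the intervals $E_i(\R^2)$. Discard also those for which
\[ |\{\theta\in[0,2\pi):\ \dist(E,\sigma(p/q,\theta))\le q^{-5}\}|>q^{-3}. \]
By (\ref{eq:thin}), (\ref{eq:nbhd}) and Fubini's theorem, this removes at most $C/q$ from $K$.

For a remaining $E$ there is $i$ with $\min E_i+q^{-2}<E<\max E_i-q^{-2}$. On a $\theta$-interval of length $cq^{-2}$, the function $E_i(\cdot,\theta)$ takes a value below $E$. This interval contains a phase $\theta_0$ with $\dist(E,\sigma(p/q,\theta_0))>q^{-5}$, and there the whole $i$-th band lies below $E$. In the same way we find $\theta_1$, with the same bound on the distance, at which the $i$-th band lies above $E$. So the numbers $N_0$ and $N_1$ of bands below $E$ at these two phases are different. We may assume that $\theta_1\ge\theta_0+1$.

\emph{An interface between them.} Let $\Delta=2\pi(p'/q'-p/q)$, and let $g(t)$ be the point of $[\theta_0,\theta_1]$ nearest to $t$. With $b'_l$ the coefficients of $h'$, define for $s\in\R$
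\[ A_s(n,n')=b'_{n'-n}\Big(\pi\tfrac pq(n+n')+g\big(\Delta(\tfrac{n+n'}2-s)\big)\Big). \]
We claim that $E$ is in the spectrum of some $A_s$.

Suppose it is not, and let $P_s=\one_{(-\infty,E)}(A_s)$. The difference $A_s-A_0$ is trace class, and continuous in $s$ in trace norm. By the Riesz formula the same holds for $P_s-P_0$. A trace class difference of two orthogonal projections has integer trace \cite{ASS}. Therefore $\tr(P_q-P_0)=0$.

On the other hand, $A_q$ is the translate of $A_0$ by $q$ sites. So $\tr(P_q-P_0)$ telescopes to the difference between the limits, at the two ends of $\Z$, of the trace of $P_0$ over one period. The translates of $A_0$ by multiples of $q$ converge strongly to $H'_{p/q,\theta_0}$ at one end, and to $H'_{p/q,\theta_1}$ at the other. Hence $\tr(P_q-P_0)=\pm(N_0-N_1)\ne0$. This proves the claim.

\emph{Truncation.} Fix such an $s$, and take a unit vector $\psi$ with $\|(A_s-E)\psi\|$ arbitrarily small. Put
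\[ t=\Delta(n-s),\qquad w=q^{-6},\qquad a=|\Delta|/w=2\pi q^5/q'. \]
On vectors supported in $\{t\le\theta_0+4w\}$, the operator $A_s$ differs from $H'_{p/q,\theta_0}$ by at most $Cw$. On such vectors $A_s-E$ is therefore bounded below by $q^{-5}/2$. Apply this to $\chi_0\psi$, where $\chi_0$ is an $a$-Lipschitz function of $n$, supported in that region and equal to $1$ on $\{t\le\theta_0+3w\}$. Since $\|[A_s,\chi_0]\|\le Ca$, the part of $\psi$ in $\{t\le\theta_0+3w\}$ has norm at most $Cq^5a$. The same holds in $\{t\ge\theta_1-3w\}$.

Let $\chi$ be an $a$-Lipschitz cutoff, supported in $\{\theta_0+w\le t\le\theta_1-w\}$ and equal to $1$ on $\{\theta_0+2w\le t\le\theta_1-2w\}$. Then $\|\chi\psi\|\ge1/2$, and
\[ \|[A_s,\chi]\psi\|\le Cq^5a^2+Ce^{-c/a}. \]
Where $g(t)=t$, the matrix elements of $A_s$ are those of $H'_{p'/q',-\Delta s}$. So the two operators agree on $\chi\psi$ up to $Ce^{-c/a}$. Consequently
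\[ \dist(E,S_+(p'/q'))\le Cq^5a^2\le Cq^{-5}/q', \]
which gives (\ref{eq:goal}).
\end{proof}

\section{Proofs of the theorems}\label{s:pfs}

The complement of $\cC$ is the countable union of the sets $\R\setminus\cA(\alpha;h^M)$, and all spectra lie in a bounded interval. So it suffices to prove Theorem~\ref{thm:main} on each of these sets. Fix $M$ and $\epsilon$. Apply Section~\ref{s:chamb} to $h^M$, with a smaller $\eta$, and let $K$ be the resulting set for a pair $(\alpha',h')$ near $(\alpha,h)$. All duals have the same $S_+$, so (\ref{eq:down}) and Proposition~\ref{prop:step} hold for $h'$ itself.

If $Me_1\ne\pm e_1$, we have in addition
\begin{equation}\label{eq:pm}
|K\cap S_+(p/q)\setminus S_-(p/q)|\le4N^2q^{-28}
\end{equation}
for the convergents $p/q$ of $\alpha'$ with index $j\ge j_0$. To see this, let $L_i^-$ and $L_i^+$ be the lines of direction $Me_1$ through a minimum and a maximum point of $E_i$. By (\ref{eq:dual}) and (\ref{eq:thin}), $|K\cap E_i(L_i^\pm)|\le2Nq^{-29}$. Both lines meet $\R\times\{\theta\}$, whatever $\theta$ is. By connectedness,
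\[ E_i(\R^2)=E_i(L_i^-)\cup E_i(\R\times\{\theta\})\cup E_i(L_i^+). \]
Hence $S_+\setminus S_-$ is covered by the $2Nq$ sets $E_i(L_i^\pm)$, and (\ref{eq:pm}) follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $(\alpha',h')=(\alpha,h)$. By Hausdorff continuity, an energy outside $S_+(\alpha)$ is eventually outside $S_+(p_j/q_j)$. By (\ref{eq:down}) and the Borel--Cantelli lemma, almost every $E\in K\cap S_+(\alpha)$ is eventually in $S_+(p_j/q_j)$. As $\epsilon$ and $M$ are arbitrary, this proves the claim for $S_+$.

For $S_-$, first take $M$ to be the identity. By (\ref{eq:thin}), almost every $E\notin\cA$ is eventually outside $\sigma(p_j/q_j,0)$, hence outside $S_-(p_j/q_j)$. By (\ref{eq:triv}), the set $\cA\setminus\cC$ is covered, up to measure zero, by the sets $\R\setminus\cA(\alpha;h^M)$ with $Me_1\ne\pm e_1$. There (\ref{eq:pm}) reduces the claim to the one for $S_+$.
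\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b), for $S_+$ and for rational $\alpha_n$]
Hausdorff continuity gives $|S_+(\alpha_n;h_n)\setminus S_+(\alpha;h)|\to0$. For the other direction, use part (a) to choose $j_1\ge\max(j_0,1/\epsilon)$ such that the $j_1$-th convergent $r$ of $\alpha$ satisfies
\[ |S_+(\alpha;h)\setminus(\cC\cup S_+(r;h))|<\epsilon . \]
For large $n$, the fraction $r$ is also the $j_1$-th convergent of $\alpha_n$, and $|S_+(r;h)\setminus S_+(r;h_n)|<\epsilon$. Let $K_n$ be the set $K$ for $(\alpha_n,h_n)$. Summing Proposition~\ref{prop:step} over the convergents of $\alpha_n$, we obtain
\[ |K_n\cap S_+(r;h_n)\setminus S_+(\alpha_n;h_n)|\le C\sum_{j\ge j_1}j^{-2}\le C\epsilon . \]
For irrational $\alpha_n$ we used here that an energy belonging to $S_+$ for all late convergents belongs to $S_+(\alpha_n;h_n)$. This proves the claim for $S_+$.

Now let the $\alpha_n$ be rational. Each is its own last convergent, and the index of that convergent tends to infinity. With $M$ the identity, (\ref{eq:thin}) gives
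\begin{equation}\label{eq:upper}
\sup_\theta|\sigma(\alpha_n,\theta;h_n)\setminus\cA|\to0 .
\end{equation}
On $\cA\setminus\cC$, the claim for $S_-$ again follows from (\ref{eq:pm}) and the claim for $S_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Write $p/q=p_j/q_j$ for the convergents of $\alpha$. In view of (\ref{eq:upper}) and Theorem~\ref{thm:main}(a), and since $\cC\subset\cA\subset S_+(\alpha)$, it remains to show that
\[ \sup_\theta|\cA\setminus\sigma(p/q,\theta)|\to0 . \]

\emph{Splitting by the direction of the velocity.} Let $\epsilon>0$. By Lemma~\ref{lem:vel}(b), the measure $Y\mapsto\tau(\one_{v_1\ne0}\one_Y(H))$ has positive density almost everywhere on $\cA$. So there are $\kappa>0$ and $\cA'\subset\cA$, with $|\cA\setminus\cA'|<\epsilon$, such that
\[ \mu(Y):=\tau\big(\one_{|v_1|\ge\kappa}\one_Y(H)\big)\ge\kappa|Y\cap\cA'|\quad\text{for all Borel }Y . \]
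Fix a large integer $D$ and a small $\zeta>0$. By Lemma~\ref{lem:vel}(a), $\one_{|v_1|\ge\kappa}$ is a finite sum of joint spectral projections $Q_l$ of $v_1,v_2$ such that $\|(v_2-c_lv_1)Q_l\|\le\zeta$ for some real $c_l$. Fix $T$ so large that the operators $r_l=v_{2,T}-c_lv_{1,T}$ satisfy
\[ \sum_l\|r_lQ_l\|_2^2\le2N\zeta^2 . \]

Divide $\R$ into intervals $I$ of length $1/L$, where $L=Dq$. Call $I$ \emph{good} if $\mu(I)>0$ and $\sum_l\|r_lQ_l\one_I(H)\|_2^2\le\zeta\mu(I)$. The other intervals meet $\cA'$ in a set of measure at most $2N\zeta/\kappa$. Let $E$ belong to a good $I$. For some $l$, the projection $\Pi=Q_l\one_I(H)$ is non-zero and $\|r_l\Pi\|_2^2\le\zeta\|\Pi\|_2^2$. Write $r=r_l$ and $s=s_{2,T}-c_ls_{1,T}$.

\emph{An approximate eigenvector at frequency $\alpha$.} Let $\varphi$ and $Z$ be as in Section~\ref{s:per}. For $B\in\cM$, the $\theta$-average of the squared Hilbert--Schmidt norm $\|\varphi B\|^2_{\rm HS}$ equals $Z\|B\|_2^2$. If $B$ has an analytic symbol, Minkowski's inequality bounds the average of $\|[B,\varphi]\Pi\|^2_{\rm HS}$ by $C(B)ZL^{-2}\|\Pi\|_2^2$. For large $q$, the average of
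\[ L^2\|(H-E)\varphi\Pi\|_{\rm HS}^2+\zeta^{-1}\|r\varphi\Pi\|_{\rm HS}^2 \]
is therefore at most $C$ times that of $\|\varphi\Pi\|_{\rm HS}^2$. Choosing a suitable phase $\theta'$ and a suitable column of $\varphi\Pi$, we find a unit vector $u$, supported in $[-L,L]$, with
\[ \|(H-E)u\|\le C/L,\qquad\|ru\|\le C\sqrt\zeta . \]
From now on $H$, $r$ and $s$ are taken at the phase $\theta'$.

\emph{Passing to frequency $p/q$.} Let $\theta$ be arbitrary. By periodicity we may assume $|\theta-\theta'|\le2\pi/q$. Set
\[ w(n)=\theta-\theta'+2\pi(p/q-\alpha)n,\qquad\Phi(n)=c_l\int_0^nw(t)\,dt . \]
The operator $\widetilde H=e^{i\Phi}H_{p/q,\theta}e^{-i\Phi}$ is obtained from $H$ by multiplying the $(n,n')$ element of each $a_m\otimes W_m$ by $\exp\big[i(m_2-c_lm_1)\,w(\frac{n+n'}2)\big]$.

Take $f=u-iswu$. We have $|w|\le CD/q$ on $[-2L,2L]$, and all the vectors below are exponentially small outside this interval. The commutators of $w$ with $H$, $r$ and $s$ are $O(q^{-2})$. Here the implied constants do not depend on $q$, $E$ or $\theta$. By Taylor's formula and (\ref{eq:cob}),
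\[ \begin{split}
(\widetilde H-E)f&=(H-E)f+(\partial_2H-c_l\partial_1H)wf+O(q^{-2})\\
&=(H-E)u-i[H,s]wu+(r+i[H,s])wu+O(q^{-2})\\
&=(H-E)u+wru+O(q^{-2}).
\end{split} \]
Also $\|f\|=1+O(1/q)$. Thus, for large $q$,
\[ \dist(E,\sigma(p/q,\theta))\le C\big(D^{-1}+D\sqrt\zeta\big)/q . \]
By (\ref{eq:nbhd}),
\[ |\cA\setminus\sigma(p/q,\theta)|\le\epsilon+2N\zeta/\kappa+C\big(D^{-1}+D\sqrt\zeta\big). \]
The right side is less than $2\epsilon$ if we first take $D$ large and then $\zeta$ small.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}(b)]
It remains to treat $S_-$ for irrational $\alpha_n$. Let $\cA_n=\cA(\alpha_n;h_n)$. By Theorem~\ref{thm:fixed}, there are rationals $r_n$ with $|r_n-\alpha_n|\to0$ and $|\sigma(r_n,0;h_n)\triangle\cA_n|\to0$. Applied to $r_n$, (\ref{eq:upper}) gives $|\cA_n\setminus\cA|\to0$. Since $S_-(r_n;h_n)\subset\sigma(r_n,0;h_n)$, the rational case gives $|\cA\setminus(\cC\cup\cA_n)|\to0$.
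\end{proof}

\begin{rmks*}\hfill
\begin{enumerate}
\item Let $h=2\cos k+f(\theta)$, $N=1$. By \cite{AFK} and Kotani theory, for almost every $E\in\cA$ the transfer matrix cocycle is analytically conjugate to rotations. For such $E$, the discriminant $D_q(E,p/q,\theta)$ is bounded by $e^{o(q)}$ in a complex strip as $p/q\to\alpha$. It is $2\pi/q$-periodic, so its oscillation over real $\theta$ tends to zero (compare \cite{JM}). The spectra of the Aubry dual at fixed phase are the sets $\{E: D_q(E,p/q,\theta)=2\cos qk\text{ for some }\theta\}$. On average over $k$, their measure inside $\cA$ thus tends to zero. Theorem~\ref{thm:fixed}, applied to the dual, gives $|\cC|=0$.
\item It is proved in \cite{Sh} that $m(\theta)=|\sigma(p/q,\theta)\cap I|$ has exponentially small mean when the Lyapunov exponent is positive on a compact set $I$, and the question of a bound for all $\theta$ is raised there. Since $m$ is $Cq$-Lipschitz, $(\max m)^2\le Cq\int_0^{2\pi} m$. So an exponential bound holds for all $\theta$, with half the rate.
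\end{enumerate}
\end{rmks*}

\section{A counterexample}\label{s:ex}

We now prove Theorem~\ref{thm:ex}. Let $R(t)$ be the rotation of $\R^2$ by the angle $t$, and let $e_1,e_2$ be the standard basis. Put
\[ b_0(\theta)=3\cos\theta\;R(\theta)e_2e_2^TR(\theta)^T,\qquad
b_1(\theta)=R(\theta-\pi\alpha)e_1e_1^TR(\theta+\pi\alpha)^T, \]
with $b_{-1}=b_1^T$ and $b_l=0$ for $|l|>1$. Consider this symbol at frequency $\beta$, and set
\[ \theta_n=\theta+2\pi n\beta,\qquad\epsilon=\pi(\beta-\alpha),\qquad f_\pm=(\cos\epsilon,\pm\sin\epsilon)^T . \]
After the substitution $\psi(n)=R(\theta_n)u_n$, the eigenvalue equation becomes
\begin{equation}\label{eq:exeq}
\begin{pmatrix}E&0\\0&d_n\end{pmatrix}u_n=y_{n+1}f_++x_{n-1}f_-,
\end{equation}
where $d_n=E-3\cos\theta_n$, $x_n=f_+^Tu_n$ and $y_n=f_-^Tu_n$.

For $\beta=\alpha$ the operator is the direct sum of the free Laplacian and a multiplication operator. Hence $\cA(\alpha)=[-2,2]$.

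Now let $0<|\epsilon|<\pi/4$. At a site with $Ed_n\ne0$, equation (\ref{eq:exeq}) is equivalent to
\begin{equation}\label{eq:scat}
x_n=g_ny_{n+1}+t_nx_{n-1},\qquad y_n=t_ny_{n+1}+g_nx_{n-1},
\end{equation}
where
\[ g_n=\frac{\cos^2\epsilon}E+\frac{\sin^2\epsilon}{d_n},\qquad t_n=\frac{\cos^2\epsilon}E-\frac{\sin^2\epsilon}{d_n}. \]
Put $\lambda=(1-\tan^2\epsilon)^{-1}>1$. For $E\ne0$, the coefficient $t_n$ vanishes exactly when $E=3\lambda\cos\theta_n$.

\begin{proof}[Proof of Theorem~\ref{thm:ex}(a)]
Let $\beta=p/q$ with $q\ge2$, and let $E\in S_-(\beta)$ with $0<|E|\le2$. Choose $\theta$ so that $E=3\lambda\cos\theta$. Then $t_n=0$ for $n\in q\Z$. By (\ref{eq:scat}), the blocks between these sites decouple: a solution can be multiplied by a different constant on each block. So the Bloch solution at energy $E$ can be made $q$-periodic. It follows that $\theta$ is a zero of
\[ P(\theta)=\det\big(H[0,\theta]-3\lambda\cos\theta\big). \]
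In the variables $u_n$, only the diagonal of this matrix depends on $\theta$. Hence $P$ is a trigonometric polynomial of degree at most $2q$, and the coefficient of $e^{2iq\theta}$ is
\[ (3/2)^{2q}(-\lambda)^q\prod_{n=0}^{q-1}\big(e^{2\pi in\beta}-\lambda\big)\ne0 . \]
So only finitely many $E$ are possible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}(b)]
Let $p/q$ be a late convergent of $\beta$, and use the above formulas at frequency $p/q$. Fix $\delta>0$; constants may now depend on $\delta$ and $\beta$. Consider a Bloch solution, normalized over one period, with energy $E=E_i(k,\theta)$, where $\delta\le|E|\le2$.

The current $J=\mathrm{Im}(\bar x_ny_{n+1})$ does not depend on $n$. By the Feynman--Hellmann formula, $|\partial_kE_i|=2q|J|$ for almost every $k$. By (\ref{eq:scat}),
\[ |J|=|t_n\,\mathrm{Im}(\bar x_{n-1}y_{n+1})|\le|t_n|\,|u_{n-1}|\,|u_{n+1}| . \]
Let $E=3\lambda\cos\theta_*$. Then $|t_n|\le C|\theta_n-\theta_*|$ whenever $|\theta_n-\theta_*|\le c$, distances being taken modulo $2\pi$. The points $\theta_n$ are $2\pi/q$-spaced, so the sum of $1/|t_n|$ over these sites in one period is at least $cq\ln q$. Since $\sum|u_{n-1}||u_{n+1}|\le1$, we get $|\partial_kE_i|\le C/\ln q$.

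Integrating over $k\in[0,2\pi/q]$ and summing over the $2q$ bands, we find
\[ |\sigma(p/q,\theta)\cap\{\delta\le|E|\le2\}|\le C/\ln q . \]
Theorem~\ref{thm:fixed} at frequency $\beta$ now gives $|\cA(\beta)\cap[-2,2]|=0$.
\end{proof}

\end{document}
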